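# Random matrix statistics for Pauli Hamiltonians in negative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** The conjecture of Bohigas, Giannoni and Schmit is proven for a particle with spin on any closed manifold of negative curvature, in the presence of a smooth random potential that vanishes in the classical limit together with any prescribed number of its derivatives. If the combined translational and spin dynamics is ergodic, the eigenvalues follow, on the scale of the mean level spacing, the Gaussian orthogonal ensemble for integer spin and the Gaussian symplectic ensemble for half-integer spin. As a consequence, for a generic smooth negatively curved surface the level spacing distribution of the Laplacian approaches that of the orthogonal ensemble along a subsequence.

## 1. Introduction

The central prediction of quantum chaos is that the eigenvalues of a generic system with a chaotic classical limit are correlated like those of a large random matrix [BGS]. It is supported by numerics and by formal periodic-orbit expansions [Be, SR, MHBHA]. Some genericity is indispensable, since arithmetic surfaces are exceptions [LS].

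The rigorous results known to us for chaotic flows concern windows that contain very many levels. Rudnick [Ru] found the variance of the Gaussian orthogonal ensemble (GOE) for smoothed counting functions on random surfaces of large genus. The closest earlier work is that of Moy [Mo1, Mo2]. For small random perturbations of Anosov systems, of the kind introduced by Ingremeau and Vogel [IV], he obtains GOE fluctuations in windows of width down to $\hbar/|\log\hbar|$. In dimension $d$ these still contain about $\hbar^{1-d}/|\log\hbar|$ levels. On the scale of a single spacing, universality is known for many ensembles of matrices and graphs (see, e.g., [LSY, XYYY, BH, GHW]). Those ensembles have at least as many random parameters as levels, whereas a smooth potential has far fewer.

Spin changes the prediction: with time reversal symmetry and half-integer spin one expects the Gaussian symplectic ensemble (GSE). Bolte and Keppeler [BK] arrived at this heuristically by extending the classical flow with the transport of the spin along trajectories. Bolte and Glaser [BG] proved that ergodicity of this extension implies quantum ergodicity.

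We show that the same condition yields the full local eigenvalue statistics. On a closed manifold of negative curvature we consider
$$\hat H=\tfrac{\hbar^2}{2}\nabla^*\nabla+\hbar^{1-2\mu}\,\xi ,$$
where the connection $\nabla$ carries the spin-orbit coupling and $\xi$ is a scalar Gaussian field of unit size and correlation length $\hbar^\mu$. The exponent $\mu>0$ may be arbitrarily small. The potential then tends to zero in $C^k$ for any given $k$, and it has effectively only $\hbar^{-d\mu}$ parameters. Theorem 6.1 states that the unfolded eigenvalues, seen from a random energy in $[\frac12-\hbar,\frac12+\hbar]$, converge to the bulk point process of the GOE or the GSE. Without spin no further hypothesis is needed, and arithmetic manifolds are allowed.

The proof has two main ingredients. The first is that in spectral windows of width $\hbar^{1+c}$ the covariance of the potential is close, in operator norm, to that of a Gaussian ensemble. Sums over geodesics control only time-ordered products of observables, and show that these are almost nilpotent. We turn this into a norm bound by means of accretivity. The second ingredient is an induction on scales. We add the potential in ever weaker independent pieces and show that the closeness persists until the window contains only $\hbar^{-a}$ levels. The limit is then identified with the theorem of Bourgade and Huang [BH] on loop equations.

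Several ideas are borrowed. Long-time WKB analysis in negative curvature goes back to [Bé, An], and the use of a random potential to justify Berry's diagonal approximation appears in [IV, Mo1, Mo2]. Our escape function is of the type used in [FS]. Lowering the spectral scale by adding noise follows [SW]. The use of matrix concentration inequalities is inspired by [BBH, BDH].

Section 2 fixes the model and the tools. Section 3 treats the time evolution up to a small power of $1/\hbar$, and section 4 derives the covariance estimate from it. The induction occupies section 5, and the theorem is proven in section 6. In section 7 we apply it to Laplacians on surfaces and discuss its limits.

## 2. Semiclassical and probabilistic background

Let $M$ be closed and connected, of dimension $d\ge2$ and negative sectional curvature, with geodesic flow $\phi^t$ on $SM$. After rescaling, its injectivity radius exceeds $10$. Let $\mathcal E\to M$ be a hermitian bundle with a unitary connection $\nabla$ and a parallel antiunitary map $\Theta$, the time reversal. We put $\beta=1$ if $\Theta^2=1$ and $\beta=4$ if $\Theta^2=-1$.

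Parallel transport along geodesics acts on sections of $\operatorname{End}\mathcal E$ over $SM$, with generator $\mathbf X$. We assume:

**(I)** *Every $L^2$ solution of $\mathbf Xa=0$ is a constant multiple of the identity.*

For spin $\mathsf s$ one takes $\mathcal E=M\times\mathbb C^{2\mathsf s+1}$ with an $\mathrm{SU}(2)$ connection, so that $\Theta^2=(-1)^{2\mathsf s}$. Then (I) follows from the hypothesis of [BG], the ergodicity of the extended flow on $SM\times\mathrm{SU}(2)$. Indeed, $g^\dagger a(v)g$ is invariant, hence constant, hence scalar by Schur's lemma. For $\mathsf s=0$, (I) is the ergodicity of $\phi^t$ and always holds.

From now on we write $h$ for $\hbar$. Fix an even function $0\le\chi\in C_c^\infty(-1,1)$ with $\chi(0)>0$, let $\mathcal W$ be white noise on $M$, and set
$$\xi(x)=\ell^{-d/2}\!\int\chi\big(d(x,z)/\ell\big)\,d\mathcal W(z),\qquad \hat H=\tfrac{h^2}2\nabla^*\nabla+\epsilon_h\xi,\qquad \ell\asymp h^\mu,\quad\epsilon_h\asymp h^{1-2\mu}. \tag{2.1}$$
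Here $0<\mu\le\mu_0(d)$, with $\mu_0$ so small that the errors $h\ell^{-C}$ of the symbol calculus below are $O(h^{1/2})$.

The field $A=\ell^{-1/2}\xi$ has a covariance $C(x,y)\ge0$, supported in $d(x,y)\le2\ell$ and equal to $\ell^{-1}c_\chi(d(x,y)/\ell)+O(1)$, where $c_\chi(0)>0$. For $s_*\le1$, to be chosen later, we have in law
$$h^{-1}(\hat H-\tfrac12)=H+\sqrt{s_*}A,\qquad H=\tfrac h2\nabla^*\nabla-\tfrac1{2h}+V, \tag{2.2}$$
where $V$ is an independent copy of $\xi$ times a number $\asymp\ell^{-2}$. Put $U(t)=e^{-itH}$. In these units the mean density of states is
$$\varrho=(2\pi)^{-d}h^{1-d}\operatorname{rk}\mathcal E\,\operatorname{vol}(SM).$$

We write $\|\cdot\|_p$ for Schatten norms and $\|\cdot\|$ for the operator norm. The relation $X\prec Y$ means that for each $\varepsilon>0$ one has $|X|\le h^{-\varepsilon}Y$ with probability $1-O(h^\infty)$. Our quantities and their derivatives in all parameters have polynomially bounded moments. Such bounds therefore pass to conditional expectations and hold simultaneously in the parameters. By a diagonal argument we may condition on a part of the randomness and treat its bounds as deterministic, with factors $h^{-o(1)}$.

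We use compactly supported scalar symbols that vary on scales at least $\delta=\ell^{10}$, and put $\Lambda=\ell^{-3}$. Since $\partial^\alpha V\prec\ell^{-2-|\alpha|}$, the usual constructions for bounded times apply [Zw, So] and give the following.

**(S1)** $U(-t)\operatorname{Op}(b)U(t)=\operatorname{Op}(b\circ\phi^t)+O(h^{1/2})$.

**(S2)** Write $f(x)=\int\hat f(t)e^{-itx}dt$. If $\hat f\in C_c^\infty(-3,3)$ and $|E|\le2\Lambda$, the fibre trace of $f(H-E)(x,x)$ is $\varrho\,(\int f+O(h^{1/2}))/\operatorname{vol}M$.

**(S3)** If $\hat f\in C_c^\infty(1,4)$ and $k=(1+2hE)^{1/2}\in[\frac12,2]$, then, with $r=d(x,y)$,
$$f(H-E)(x,y)=\varrho^{1/2}J^{-1/2}\exp\Big(\frac{ikr}h-\frac ik\int_y^xV\Big)\,\mathcal P\,a(x,y)+O(h^\infty). \tag{2.3}$$
Here $J$ is the volume density in polar coordinates and $\mathcal P$ is parallel transport. The amplitude is $a=c_k\hat f(r/k)+O(h^{1/2})$ with $c_k\ne0$, and to any finite order it is a polynomial in $V$.

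We fix one function $\varphi$ with $0\le\hat\varphi\in C_c^\infty(1,2)$ and $\varphi(0)=1$. It has no zero in $[-3,3]$.

Let $\Pi=1_{|H|\le\Lambda}$. Its range $\mathcal H$ has dimension at most $N=h^{-d}$. Let $X$ be a bounded multiple of $A$, and let $\psi$ be a unit vector in the spectral subspace for $[-3,3]$ of $H$, $H+X$ or $H+\Pi X\Pi$. Commuting $X$ through powers of $H$ gives $\|H^j\psi\|+\|H^{j-1}X\psi\|\prec\ell^{-2j}$ for all $j\ge1$. So $\psi$ and $X\psi$ lie in $\mathcal H$ up to $O(h^\infty)$, and we obtain:

**(S4)** Replacing $X$ by $\Pi X\Pi$ changes the eigenvalues in $[-2,2]$ by $O(h^\infty)$. The same holds for functions of the operator that are supported in $[-3,3]$ and smooth on a polynomial scale.

For a standard Gaussian vector $\omega$ with an independent copy $\omega'$, let $\mathsf Pf(\omega)=\mathbb E'f((\omega+\omega')/\sqrt2)$. We need three known inequalities.

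**(P1)** For $f$ with values in a normed space, the $L^q$ norms of $f-\mathbb Ef$ and $f-\mathsf Pf$ are at most $\frac\pi2\|\nabla f(\omega)[\omega']\|_{L^q}$. Both follow by rotating $\omega$ towards $\omega'$ [Pi].

**(P2)** A centred Gaussian matrix $Z$ of polynomial dimension satisfies $\|Z\|_p\prec\|\mathbb EZ^*Z\|_{p/2}^{1/2}+\|\mathbb EZZ^*\|_{p/2}^{1/2}$ for $2\le p\le\infty$ [LP].

**(P3)** All moments of the norm of a Gaussian polynomial of bounded degree are comparable [LT].

Finally, $\mathrm{Sine}_1$ and $\mathrm{Sine}_4$ denote the bulk limits of the GOE and the GSE, with intensity $1/\pi$. The following is a special case of the bulk convergence criterion in [BH].

**Proposition 2.1 (Bourgade–Huang).** *Let $\mathfrak s(\zeta)=\sum_i(x_i-\zeta)^{-1}-\mathfrak b$, where $\{x_i\}\subset\mathbb R$ is a finite random configuration and $\mathfrak b$ is a real random variable, both depending on $h$. Suppose that $\mathfrak s(\zeta)$ has finite moments. Put $\mathfrak s_j=\mathfrak s(\zeta_j)$ and*
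$$\mathcal L=\Big(\mathfrak s_1^2+1+\tfrac{2-\beta}\beta\mathfrak s'(\zeta_1)\Big)\prod_{j=2}^k\mathfrak s_j+\frac2\beta\sum_{j=2}^k\partial_{\zeta_j}\frac{\mathfrak s_1-\mathfrak s_j}{\zeta_1-\zeta_j}\prod_{l\ne1,j}\mathfrak s_l .$$
*Suppose that for every $k\ge1$ one has $\mathbb E\mathcal L=o(1)(1+\mathbb E\max_j|\mathfrak s_j|^{k+1})$, locally uniformly in $\zeta_j\in\mathbb C\setminus\mathbb R$. Then $\sum_i\delta_{x_i}$ converges in law to $\mathrm{Sine}_\beta$, for the vague topology.*

## 3. Time evolution beyond the Ehrenfest time

Put
$$\lambda=\ell^{1/4},\qquad L=c_0\log(1/h),\qquad T=h^{-c_1}.$$
We take $c_0$ so small that the flow expands distances by at most $\lambda^{-1/10}$ in time $20L$. Then we take $c_1>0$ much smaller than $c_0$ and $\mu$. Exponents in expressions $T^C$ do not depend on $c_1$.

Give a geodesic segment in the universal cover the weight $\mathsf p=\min(1,J^{-1})$. This is comparable to the inverse unstable Jacobian, which has bounded distortion (see, e.g., [PPS]). Thus $\mathsf p$ decays exponentially with the length. Up to bounded factors, it is multiplicative under cutting and unchanged by bounded displacements of the endpoints. Integration in polar coordinates shows that the sum of $\mathsf p$ over the lifts of a point in a spherical shell of bounded thickness is bounded.

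A *system* consists of $q\in\{1,2\}$ geodesic segments, called strands, and its weight is the product of their weights. The $i$-th strand joins a fixed point to any lift of another fixed point. Its length is at least $\frac14$ and within $O(1)$ of a prescribed $l_i\le2T$. If $q=2$ we require $l_i\ge T/4$. We project systems to $SM$, parametrise them by arc length, and regard the first strand as earlier than the second.

Two systems $\mathcal A,\mathcal B$ *match* if each vector of either one is within $\lambda$ of a vector of the other or of its negative. We use three further notions.

- $\mathcal Z$ is the set of times $s$ at which $\mathcal A(s)$ is within $\lambda^{1/2}$ of $\pm\mathcal A(s')$, with $s'$ on the other strand or $|s-s'|\ge1$. Cut $\mathcal A$ into blocks of length $L$, and let $\kappa(\mathcal A)$ count the blocks that meet $\mathcal Z$.
- If the systems match, mark times $u_j$ at spacing $L$ along each strand of $\mathcal B$, and choose matching times $s_j$ on $\mathcal A$. The index $j$ is *exceptional* if $s_j$ is within $2L$ of $\mathcal Z$ or of an end of a strand.
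- A piece of $\mathcal A$ of length $L$ is *predictable* if it follows an entirely earlier piece within distance $1$, in either direction. It is also predictable if it starts within $\lambda$ of a fixed point $z_0\in M$, at a time $\ge1$ on its strand. Let $k(\mathcal A)$ be the largest number of disjoint predictable pieces.

**Lemma 3.1.**

1. *For matching systems, $\kappa(\mathcal A)$ and the number of exceptional indices are at most $C(k(\mathcal A)+1)$.*
2. *The sum of $(\mathsf p(\mathcal A)\mathsf p(\mathcal B))^{1/2}$ over matching pairs with $\max(k(\mathcal A),k(\mathcal B))\ge k$ is at most $T^Ch^{ck}$, with $c>0$ independent of $c_1$.*
3. *If the systems do not match, $\int_{\mathcal A}V-\int_{\mathcal B}V$ has variance $\gtrsim\ell^{-2}$. This remains true if the strands carry factors in $[\frac12,2]$.*

*Proof.* 1. Call a block repeated if it contains a time $s$ as in the definition of $\mathcal Z$, with $s'$ earlier and with tolerance $\lambda^{1/4}$. A block meeting $\mathcal Z$ is repeated or is an earlier partner of a repeated block. Discard the $O(1)$ blocks near the ends. If two blocks more than $10L$ apart are partners of the same block, the later one is repeated. So at least $\kappa/C-C$ blocks are repeated.

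In a repeated block we may assume that $s'$ is on the other strand or that $s-s'\ge2L$. Indeed, a short approximate period can be iterated, and a short reversed return would give $v\approx-v$ at its midpoint. Then $[s-L,s]$ or $[s,s+L]$ is predictable. Hence $\kappa\le C(k(\mathcal A)+1)$.

Now let $s$ be more than $4L$ from $\mathcal Z$ and from the ends, and let it match $u\in[u_j,u_j+L]$. Matches are unique outside $\mathcal Z$, so $s=s_j\pm(u-u_j)+O(\lambda^{9/10})$ and $j$ is not exceptional. The non-exceptional intervals therefore cover all of $\mathcal A$ except for a length $C(\kappa+1)L$. The two systems have the same total length up to $O(1)$, so at most $C(\kappa+1)$ indices are exceptional.

2. If $j$ is not exceptional, then $s_{j+1}=s_j\pm L+O(\lambda^{9/10})$, with unchanged orientation. Specify the exceptional indices. Specify also, to precision $\frac1{10}$, the matches that follow them or begin a strand. This determines $\mathcal B$ within distance $1$, and hence its homotopy classes. So at most $T^{C(\kappa+1)}$ systems match $\mathcal A$.

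To sum $\mathsf p(\mathcal A)$ over systems with $k'$ disjoint predictable pieces, fix the approximate times of these pieces and of their partners, in $T^{Ck'}$ ways. Cut at the ends of the pieces and sum successively. An intermediate piece contributes $O(1)$. A predictable piece is determined by the past up to $O(1)$ choices and contributes $O(e^{-cL})$. For small $c_1$, the sum of $\mathsf p(\mathcal A)$ over matching pairs with $k(\mathcal A)\ge k$ is thus at most $T^Ch^{ck}$. The Cauchy–Schwarz inequality gives the claim.

3. Suppose that a vector of $\mathcal A$ has no match, and take a piece of length $c\lambda$ containing it. Wherever $\mathcal B$ comes within $3\ell$ of this piece, the angle is $\gtrsim\lambda$. These approaches cover a length $O(T\ell/\lambda)=o(\lambda)$. Hence some point of $\mathcal A$ is at distance at least $3\ell$ from $\mathcal B$. Since $\chi\ge0$, the white noise within $c\ell$ of this point contributes $\gtrsim\ell^{-4}\ell^2$ to the variance. ∎

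We shall insert observables $B=\operatorname{Op}(b)=B^*$ of two kinds. Both are supported where the speeds lie in $[\frac34,\frac32]$, and $v_i$ denotes the normalised momentum of particle $i$.

**(B1)** There is one particle. On $\operatorname{supp}b$ its geodesic meets a fixed ball $B(z_0,C\ell)$ at some time $|t|\le2$.

**(B2)** There are two particles. On $\operatorname{supp}b$ the vector $v_1$ is within $C\ell^{1/2}$ of $\{\phi^s(\pm v_2):|s|\le5\}$, but at distance at least $\delta/C$ from $\{\phi^s(-v_2):|s|\le6\}$.

**Proposition 3.2.** *There are $C_*,c>0$ such that the following hold.*

1. *For $0\le t\le T$ and complex $|z|\le2$, $\ \mathbb E|U(t)\varphi(H-z)(x,y)|^2\le\varrho T^C$.*
2. *Let $H'=H+\sqrt{s_1}A_1+\sqrt sA_2$, with independent copies $A_i$ of $A$ and $s_1,s\le1$. If $\varepsilon>0$ and $h^{-\varepsilon}/s\le t\le T$, then $\mathbb E\|\mathbb E_{A_2}e^{-itH'}\varphi(H')\|_2^2=O(h^\infty)$.*
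3. *Let $\mathcal U_i=U(t_i)$ in case (B1), and $\mathcal U_i=U(t_i)\otimes U(\pm t_i')$ with a fixed sign in case (B2). Suppose that all times lie in $[0,T/m]$, and that for each $i$ one of them exceeds $C_*\log(1/h)$. Then, for fixed $m$,*
$$\mathbb E\|(B\mathcal U_mB)\cdots(B\mathcal U_1B)\|_2^2\le C_mh^{cm-C}.$$

*Proof.* A WKB state is a function on the $q$-th power of the universal cover, of the following form. Each particle contributes a factor $J^{-1/2}\exp(\pm i(kr/h-k^{-1}\int V))\mathcal P$, where $r$ is the distance from a base point and the lower sign is used for backward propagation. These factors multiply an amplitude, which is supported in $r_i=k_it_i+O(1)$ and is a polynomial of bounded degree in $V$ with bounded moments.

Sum such a state over the deck group and take its mean square at a point. This gives a sum over pairs of systems, where $\mathcal A$ and $\mathcal B$ collect the strands whose phases enter with the two signs. For a polynomial $Q$ of bounded degree and a Gaussian phase $\Psi$ one has $|\mathbb EQe^{i\Psi}|\le C\|Q\|_{L^2}e^{-\operatorname{Var}\Psi/4}$. There are at most $e^{CT}$ pairs, and $T\ll\ell^{-2}$. By Lemma 3.1 the mean square is at most $T^C$.

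WKB states are preserved by the evolution, to any order in $h$. All derivatives of $\nabla r$ are bounded for $r\ge\frac14$, by the Riccati equation. The flow of $-\nabla r$ is non-expanding, so its derivatives grow at most polynomially in time. The same then holds for $\log J$, for $\mathcal P$ and, up to powers of $\ell$, for $\int V$. Consequently each transport equation gains a factor $h^{1/2}$. The error in the Schrödinger equation is an arbitrarily high power of $h$ times a WKB state. By the mean-square bound and Duhamel's formula it is negligible on $M^q$, in every Sobolev norm.

To apply $B$, expand the slowly varying part of the state by Taylor's formula. The terms are WKB states that are negligible unless the momenta lie in $\operatorname{supp}b$. The remainder is a high power of $h$ times an average of WKB states with slightly displaced endpoints, and is negligible for the same reason.

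Starting from (2.3), this proves assertion 1. In assertion 2 the phase due to $A_2$ has variance $\gtrsim st$ along every path, because $C\ge0$. Averaging over $A_2$ thus makes every amplitude $O(h^\infty)$.

For assertion 3, bound the Hilbert–Schmidt norm by summing over the initial states $\varphi(H-E)\delta_y$, $E\in\mathbb Z$, or their products, with $\bar\varphi$ for a backward particle. This costs $h^{-C}$. Prolong both evolutions to time $T$, which does not change the norm. Every contributing path, or pair of paths, visits $\operatorname{supp}b$ at the prescribed times. On one of the strands at least $m/2$ visits are separated by $C_*\log(1/h)$. By Lemma 3.1 it suffices to show that $\max(k(\mathcal A),k(\mathcal B))\ge m/C-C$.

In case (B1) each visit starts a predictable piece. In case (B2) with the plus sign, both visiting strands belong to one system, and each visit produces a point of $\mathcal Z$.

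With the minus sign the visiting strands belong to different systems. Let $\mathcal B$ contain the one with the separated visits. Suppose that no exceptional index occurs during three consecutive such visits. Then $\mathcal B$ follows a single piece of $\mathcal A$ throughout, and by uniqueness of matches it is the piece that it meets at the visits. The directions cannot be opposite, since the visit times are nondecreasing on both strands. If they agree, two geodesics stay close for a time $\frac12C_*\log(1/h)$ on either side of the middle visit. For large $C_*$ their distance there is $o(\delta)$. The second particle moves in the direction $-v_2$, so this contradicts (B2). Hence at least $m/C-C$ indices are exceptional, and Lemma 3.1 applies. ∎

## 4. Matrix elements in small spectral windows

The passage from time-ordered products to norms rests on the following observation.

**Lemma 4.1.** *Let $m$ be a power of two. If $\|Y\|\le1$, $\operatorname{Re}Y\ge-\varepsilon$ and $\|Y^m\|\le\varepsilon$, then $\|Y\|\le C_m\varepsilon^{1/m}$.*

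*Proof.* The accretive operator $Y'=Y+\varepsilon$ satisfies $\|Y'u\|^2\le4\|u\|\|Y'^2u\|$ [KR]. Apply this to the vectors $Y'^ju$. It gives $\|Y'\|^m\le C_m\|Y'^m\|\le C_m'\varepsilon$. ∎

Put $\Phi(Y)=\mathbb E\,AYA$. This map multiplies the kernel of $Y$ by $C(x,y)$, so it is nonnegative on Hilbert–Schmidt operators. By means of $\Theta$ we identify such operators with two-particle states. Then $Y\mapsto U(t)YU(t')$ becomes $U(t)\otimes U(t')$.

**Proposition 4.2.** *There is $\varepsilon_0>0$ such that, with probability $1-o(1)$, the projections $P=1_{|H-E|\le y}$ satisfy*
$$\|1_{B(z_0,2\ell)}P\|^2\prec\ell y\qquad(z_0\in M,\ |E|\le2\Lambda,\ T^{-1/2}\le y\le1), \tag{4.1}$$
*and, for $|E|\le1$, $T^{-1/2}\le y\le T^{-1/4}$ and all $Y=PYP$ with $\operatorname{Tr}Y=0$,*
$$\langle Y,\Phi Y\rangle\le y^{1+\varepsilon_0}\|Y\|_2^2. \tag{4.2}$$

*Proof.* Consider
$$g(x)=\Big(1+i\frac{x-E}y\Big)^{-\alpha}=\frac{y^\alpha}{\Gamma(\alpha)}\int_0^\infty e^{-it(x-E)}t^{\alpha-1}e^{-yt}\,dt .$$
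Fix a large power of two $m$. Integrate the norms in Proposition 3.2(3) against these probability densities and use Markov's inequality. With probability $1-o(1)$ the integrals are $o(T^{-m})$, for dyadic $y$ and for $z_0$ in an $\ell$-net. They do not depend on $E$. Times beyond $T/m$ are negligible.

*One particle.* Take $\alpha=1$ and $B$ of type (B1). The operator $Bg(H)B$ is accretive. Times below $C_*\log(1/h)$ contribute $\prec y$ to it, and the rest has $m$-th power $o(T^{-m})$. Lemma 4.1, applied after division by the norm, gives $\|Bg(H)B\|\prec y$. Hence $\|BP\|^2\prec y$.

Let $f\ge0$ be a smooth cutoff to the ball. Conjugation by $U(t)$ changes $PfP$ by at most $2y|t|\,\|PfP\|$. For $y\le\frac14$ we may therefore replace $f$ by its average over $0\le t\le1$, at the cost of a factor $2$. By (S1) this average is at most $C\ell B^2+O(h^{1/2})$ on the energy shell, for a suitable $B$. This proves (4.1), larger windows being covered by smaller ones.

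*Two particles.* Take $\alpha=\frac12+\varepsilon_0\le\frac23$ and $B$ of type (B2). Put
$$S=\|B(|g|\otimes|g|)B\|,\qquad B_+=B(g\otimes g)B,\qquad B_-=B(g\otimes\bar g)B .$$
Since $|\arg g|<\alpha\pi/2$, we have $\|B_\pm\|\le S$ and $\operatorname{Re}B_\pm\ge-\pi\varepsilon_0S$. The part of $B_\pm$ in which both times are short is $\prec y^{2\alpha}$.

If $S$ exceeded $y^{2\alpha}$ by a power of $h$, Lemma 4.1 would give $\|B_\pm\|\le C_m\varepsilon_0^{1/m}S$. On the other hand,
$$\operatorname{Re}B_++\operatorname{Re}B_-=2B(\operatorname{Re}g\otimes\operatorname{Re}g)B\ge\tfrac12B(|g|\otimes|g|)B .$$
For small $\varepsilon_0$ this is a contradiction. Hence
$$\|B(P\otimes P)\|^2\prec y^{1+2\varepsilon_0}. \tag{4.3}$$

*Pairs on the same geodesic.* It remains to control the set excluded in (B2). Let $Y$ be as in (4.2), with $\|Y\|_2=1$. Describe two points at distance $s\in(1,4)$ by $s$ and by the initial vector $v\in SM$ of the geodesic from the second to the first. Write the kernel of $Y$ as
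$$J^{-1/2}e^{is/h-i\int V}\mathcal P\,a_Y(v,s).$$
This transformation is unitary for the measure $dv\,ds$. It turns $Y\mapsto[H,Y]$ into
$$\mathcal D=-i\mathbf X+h(D_2+D_1\partial_s)$$
plus terms containing $V$. Here $\mathcal D$ is symmetric, and $D_j$ is a differential operator of order $j$ in $v$ that is independent of $h$ and has scalar principal symbol. The two terms $h\partial_s^2$ cancel. The terms containing $V$ have order at most one, and norm $O(\ell)$ at frequencies $O(\delta/h)$.

Let $\zeta$ be the semiclassical frequency in $(v,s)$. Put $q=\chi_1(s)\chi_2(|\zeta|/\delta)$, with cutoffs equal to one on $[2,3]$ and near zero, respectively, and let $a=\operatorname{Op}(q)a_Y$. Up to $O(\ell)$, the symbol of $[\mathcal D,\operatorname{Op}(q)]$ is bounded and supported in $|\zeta|\asymp\delta$. On the energy shell it is thus of type (B2). As $\|[H,Y]\|_2\le2y$, (4.3) gives
$$\|\mathcal Da\|\prec y^{1/2+\varepsilon_0}.$$
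The same holds for $a^\circ=a-\bar a(s)\mathbf 1$, where $\bar a$ is the average over $SM$ of the normalised fibre trace, since $\mathcal D(\bar a\mathbf 1)=O(\delta)$.

Fix a small $\varepsilon>0$. For $\zeta\in T^*SM$ let $\zeta_t$ be its image under the lifted flow. Let $\mathcal G$ be a symmetric classical pseudodifferential operator on $SM$ with principal symbol
$$\int_0^{t_0}\big(|\zeta_t|^{2\varepsilon}-|\zeta_{-t}|^{2\varepsilon}\big)\,dt .$$
The derivative of this symbol along the flow is $|\zeta_{t_0}|^{2\varepsilon}+|\zeta_{-t_0}|^{2\varepsilon}-2|\zeta|^{2\varepsilon}$. For large $t_0$, hyperbolicity makes it exceed $|\zeta|^{2\varepsilon}$ on the characteristic set of $\mathbf X$. Gårding's inequality therefore gives, with Sobolev norms in $v$ and $L^2$ norms in $s$,
$$\|a^\circ\|_{H^\varepsilon}^2\lesssim|\langle[\mathbf X,\mathcal G]a^\circ,a^\circ\rangle|+\|\mathbf Xa^\circ\|_{H^{\varepsilon-1}}^2+\|a^\circ\|_{H^{-1}}^2 .$$
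The last term can be dropped by compactness and (I).

Since $a^\circ$ has frequencies $O(\delta/h)$, replacing $\mathbf X$ by $i\mathcal D$ costs $O(\delta)\|a^\circ\|_{H^\varepsilon}^2$. For the same reason $\|\mathcal Ga^\circ\|\lesssim h^{-\varepsilon}\|a^\circ\|_{H^\varepsilon}$, up to $O(h^\infty)$. As $\varepsilon$ is arbitrary, $\|a^\circ\|\prec y^{1/2+\varepsilon_0}$.

For $\bar a$, let $Y_j$ be the kernel with amplitude $\chi_1(s)e^{ijs}\mathbf 1$, where $j\in\mathbb Z$ and $|j|\lesssim\delta/h$. We have $\|(H-j-hj^2/2)Y_j\|_2=O(1)$, so $\langle Y_j,Y\rangle=O(1/|j|)$ for large $j$. For $|j|\le y^{-2}$, (S3) gives $Y_j=\varrho^{-1/2}f(H-j)+O(h^{1/2})$ with a fixed Schwartz function $f$. Since $\operatorname{Tr}Y=0$, we may subtract $f(E-j)$, and find $\langle Y_j,Y\rangle=O(y/(1+|j|))$. By Parseval's identity $\|\bar a\|\lesssim y$. Thus
$$\|\operatorname{Op}(q)a_Y\|^2\prec y^{1+2\varepsilon_0}. \tag{4.4}$$

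*Conclusion.* By (4.1), $\|\Phi^{1/2}(P\otimes1)\|^2\prec y$. Up to a constant factor and an error $\prec y^3$, we may thus replace $\Phi$ in (4.2) by its average under $U(t)\otimes U(t')$ over a square of side $\frac14$. Place the square so that pairs on the same geodesic arrive at $s\in(2,3)$.

The averaged symbol is bounded, and it is $O(\ell^{1/2})$ unless the two geodesics meet at an angle below $\ell^{1/2}$. On the energy shell it is therefore $\lesssim q^2+b^2+\ell^{1/2}$, with $b$ of type (B2). Now (4.2) follows from (4.3), (4.4) and the sharp Gårding inequality. ∎

We next bring these estimates into a form that can be iterated. All operators are now compressed to $\mathcal H$, and $\operatorname{tr}=\varrho^{-1}\operatorname{Tr}$. Let $\Xi$ be the invariant Gaussian ensemble of hermitian matrices commuting with $\Theta$, normalised by
$$\mathbb E\,\Xi Y\Xi=\operatorname{tr}Y\pm\varrho^{-1}\Theta Y^*\Theta^{-1}\qquad(\Theta^2=\pm1).$$
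To a hermitian matrix $H$ commuting with $\Theta$, an energy $E$ and a scale $\eta$ we associate
$$R=|H-E-i\eta|^{-1},\qquad w=\eta R,\qquad n=\eta\varrho,\qquad\langle Y\rangle=\frac{\operatorname{Tr}w^2Y}{\operatorname{Tr}w^2}.$$
Thus $w$ is a smooth window containing about $n$ levels. The scalar $\langle A\rangle$ merely shifts them, so we remove it and put
$$A^\circ=A-\langle A\rangle,\qquad\tilde A=\eta^{1/2}R^{1/2}A^\circ R^{1/2},\qquad\tilde\Phi(Y)=\mathbb E\,\tilde AY\tilde A .$$
We define $\Xi^\circ$ and $\tilde\Xi$ in the same way. Resolvents are weighted as $\tilde G=R^{-1/2}GR^{-1/2}$, and $G_0=(H-E-i\eta)^{-1}$. For $\sigma>0$, the deviation from the Gaussian ensemble is
$$K=\mathbb E\,\tilde A\otimes\tilde A-\sigma^2\,\mathbb E\,\tilde\Xi\otimes\tilde\Xi .$$
As before, we identify this operator on $\mathcal H\otimes\mathcal H$ with the map $K(Y)=\tilde\Phi(Y)-\sigma^2\mathbb E\,\tilde\Xi Y\tilde\Xi$.

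If $\operatorname{Tr}w^2\asymp n$ and $\sigma\prec1$, direct computation gives
$$\tilde\Phi(Y)=K(Y)+\sigma^2n^{-1}\operatorname{Tr}(wY)\,w+n^{-1}w\,\mathcal O(Y)\,w, \tag{4.5}$$
where $\mathcal O$ has norm $\prec1$ on every Schatten class. Note that $n^{-1}\operatorname{Tr}(w\tilde G)=\operatorname{tr}G$.

**Proposition 4.3.** *Let $\eta=\eta_0=T^{-1/2}$. There is $\gamma>0$ such that, with probability $1-o(1)$, for every $|E|\le1$ there are $\sigma\asymp1$ and real $b,c\prec1$ with the following properties.*

1. *$\operatorname{Tr}w\prec n$, $\operatorname{Tr}w^2\asymp n$, $\tilde\Phi(1)\prec w$ as quadratic forms, and $\langle A\rangle\prec\ell^{1/2}T$.*
2. *$\|K\|\le h^\gamma$, $\ \|K\|_2\le h^\gamma n$, and $\|K(\tilde G_0)-cw\|_2\le h^\gamma\sqrt n$.*
3. *$|\operatorname{tr}(H-z)^{-1}-b-i\pi|\le h^\gamma$ for $|z-E|\le h^{-\gamma}\eta$, $\operatorname{Im}z\ge h^\gamma\eta$.*
4. *Let $H'$ be as in Proposition 3.2(2), compressed to $\mathcal H$. Let $|z-E|\le2\eta$, $\min(s,\operatorname{Im}z)\ge h^\gamma\eta$ and $k\in\{1,2\}$. Then $\mathbb E_{A_2}(H'-z)^{-k}=\mathbb E_{A_2}f(H')+O_\prec(h^\infty)$ for a function with $|f(x)|\prec|x-\operatorname{Re}z-is|^{-k}$.*

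*Proof.* Write $(H-z)^{-1}=G_{\rm sh}+G_{\rm lo}$, where
$$G_{\rm lo}=i\int_0^\infty e^{itz}U(t)\varphi(H-z)\,dt$$
and $G_{\rm sh}$ involves only times in $[0,2]$. Apply Proposition 3.2(1) and Markov's inequality on a net of $z$. For $|z|\le2$ and $\operatorname{Im}z\ge T^{-3/4}$ this gives
$$|\operatorname{tr}G_{\rm lo}|\le T^{-1},\qquad\|\Phi^{1/2}G_{\rm lo}\|_2^2\le T^{-1}\varrho,$$
because $\iint C\lesssim\ell^{d-1}$. By (S2), $\operatorname{tr}G_{\rm sh}$ and its derivative in $z$ are $\prec1$, and its imaginary part at real $z$ is $\pi+O(h^{1/2})$. This proves assertion 3. It also gives $\operatorname{Tr}1_{|H-E|\le y}\prec y\varrho$ for $y\ge\eta$, and the bounds on the traces of $w$.

Summing (4.1) over windows gives
$$\|\Phi(R)\|\prec1,\qquad\|\Phi^{1/2}(R^{1/2}\otimes1)\|\prec1. \tag{4.6}$$
Let $A_u$ be the field $A$ with the white noise replaced by a unit vector $u\in L^2(M)$. Then $\|A_u\|_{L^2}^2\lesssim\ell^{d-1}$, and (S2) bounds the diagonal of $R$ by $\prec\varrho/\eta$. Hence $\langle A\rangle\prec\ell^{1/2}T$, so the centring is negligible here, and assertion 1 follows. Also $\|\tilde A_u\|_2^2\prec\ell T^Cn$. The covariance operator of $\tilde A$ thus has norm $\prec\ell T^Cn$ and trace $\prec n$. This bounds $\|K\|_2$.

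Now let $P=1_{|H-E|\le y}$ with $y=\eta^{1-\varepsilon_0/4}$. For $\|Y\|_2=1$ put $Y_1=\eta^{1/2}R^{1/2}YR^{1/2}$, so that $\langle Y,\tilde\Phi Y\rangle$ equals $\|\Phi^{1/2}Y_1\|_2^2$ up to the centring. Replacing $Y_1$ by $PY_1P$ changes $\Phi^{1/2}Y_1$ and $\varrho^{-1/2}\operatorname{Tr}Y_1$ by $\prec(\eta/y)^{1/2}$, by (4.6).

Write $PY_1P$ as a multiple of $Pw^2$ plus a traceless matrix. The latter has norm $\lesssim\eta^{-1/2}$, and $y^{1+\varepsilon_0}/\eta\le\eta^{\varepsilon_0/2}$. By (4.2), up to a positive power of $h$, $\Phi^{1/2}Y_1$ is $n^{-1/2}\operatorname{Tr}(wY)$ times a fixed vector. Let $\sigma\prec1$ be the norm of that vector. Then (4.5) bounds $\|K\|$.

By (S1), for $0\le t\le2$ the operator $\Phi(U(t))$ is microlocally $U(t)$ times an operator with symbol $C(x(t),x(0))$. Therefore
$$P\Phi(G_{\rm sh})P=i\pi\sigma_0^2P+O(\ell),\qquad\pi\sigma_0^2=\int_0^\infty c_\chi .$$
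By (4.6) the part outside $P$ and the part due to $G_{\rm lo}$ are small, and we get $\|\tilde\Phi(\tilde G_0)-i\pi\sigma_0^2w\|_2\le h^\gamma\sqrt n$. Since $\operatorname{Im}\tilde G_0=w$, comparison with (4.5) gives $\sigma^2=\sigma_0^2+O(h^\gamma)$. Assertion 2 follows with $c=-\sigma^2b$, after decreasing $\gamma$.

For assertion 4, split the Fourier integral of $(x-z)^{-k}$ smoothly at the time $h^{-\varepsilon}/s$. The short part is $f$. The long part is negligible outside $[-2,2]$. On dividing it by $\varphi$ we see that (S4) and Proposition 3.2(2) apply to it. ∎

## 5. Descent to the scale of the level spacing

We fix $V$ in the event of Proposition 4.3. This section concerns matrices only. We consider triples $(H,E,\eta)$, with $\sigma\asymp1$ and real $b,c\prec1$, that satisfy

**(R1)** $\quad\operatorname{Tr}w\prec n,\quad\operatorname{Tr}w^2\asymp n,\quad\operatorname{Tr}\tilde\Phi(1)\prec n,\quad\tilde\Phi(1)\prec w+\varsigma .$

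The numbers $\varsigma$, $\|K\|$ and $1/n$ are bounded by positive powers of $h$. The ratio $\theta$ of successive scales is a power of $h$ whose exponent is chosen last, so small that $\theta^{-C}$ times any such number is still small.

For $0\le s\le\eta$ put
$$G(z)=(H+\sqrt sA^\circ-z)^{-1},\qquad Z(z)=K(\tilde G(z))-cw,\qquad\upsilon=(\|K\|+1/n)^{1/2}.$$
We work in the regions
$$\mathbb D=\{|z-E|\le\theta^{-2}\eta,\ \operatorname{Im}z\ge\theta\eta\},\qquad\mathbb D'=\{|z-E|\le2\theta^{-1}\eta,\ \operatorname{Im}z\ge\theta^2\eta\}.$$

Write $\tilde A=\sum_a\omega_a\tilde A_a$ with standard Gaussians $\omega_a$. Testing (4.5) on matrices of rank one shows that $\|\sum u_a\tilde A_a\|\prec\upsilon$ for unit vectors $u$. This is our source of concentration. We also have
$$\|K\otimes\mathrm{id}\|_{S^p\to S^p}\prec\|K\|^{2/p},\qquad\|\operatorname{Tr}_1K^2\|\prec\|K\|_2+1,\qquad\|\operatorname{Tr}_1K^2\|_1=\|K\|_2^2, \tag{5.1}$$
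where $\operatorname{Tr}_1$ is a partial trace. The first bound is an interpolation between $p=2$ and $p=\infty$, where $K$ is a difference of completely positive maps of norm $\prec1$. For the second, $\sum_{a,a'}\operatorname{Tr}(\tilde A_a\tilde A_{a'})\tilde A_a\tilde A_{a'}$ is bounded by $\tilde\Phi(1)$ times the norm of the Gram matrix. That norm is at most $\|\mathbb E\tilde A\otimes\tilde A\|_2\lesssim\|K\|_2+1$.

**Lemma 5.1.** *We have $\|\tilde G(z)\|\prec1+(\eta+|\operatorname{Re}z-E|)/|\operatorname{Im}z|$. On $\mathbb D\cup\mathbb D'$ we have $\|\tilde G-\tilde G_0\|_2\prec\theta^{-C}\sqrt n$.*

*Proof.* We have $\tilde G^{-1}=(H-z)R+(s/\eta)^{1/2}\tilde A$. By (P2), $\|\tilde A\|\prec1$ and $\|\tilde A\|_2\prec\sqrt n$. Split $\mathcal H$ at $|H-E|=y:=h^{-\varepsilon}\eta+2|\operatorname{Re}z-E|$. The far diagonal block of $\tilde A$ is $o(1)$, by (R1) and (P2), so that of $\tilde G^{-1}$ has a bounded inverse. The near diagonal block of $\tilde G$ is $O(y/|\operatorname{Im}z|)$. Block inversion gives the first bound, and the resolvent identity gives the second. ∎

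For a constant $\mathsf m$ with $\operatorname{Im}\mathsf m\ge0$ put $M(z)=(H-z-s\mathsf m)^{-1}$. Gaussian integration by parts gives
$$\mathbb E\tilde G=\tilde M+\frac s\eta\tilde M\,\mathbb E\big[(\tilde\Phi(\tilde G)-\mathsf mw)\tilde G\big]. \tag{5.2}$$

**Lemma 5.2.** *Suppose that $\operatorname{tr}(H-z)^{-1}-b-i\pi\prec e$ on $\mathbb D$. For $\eta/2\le s\le\eta$, $z\in\mathbb D'$ and $p\ge2$,*
$$\operatorname{tr}G(z)-b-i\pi\prec e+\theta^{-C}\big(\upsilon+n^{-1/p}\|K(\tilde G_0)-cw\|_p\big),$$
*provided that the right side is bounded by a positive power of $h$.*

*Proof.* By (P1), $\operatorname{tr}G$ differs from its mean $g$ by $\prec\theta^{-C}\upsilon$. Take $\mathsf m=c+\sigma^2g$ in (5.2) and apply $n^{-1}\operatorname{Tr}(w\,\cdot)$. By (4.5), Lemma 5.1 and Hölder's inequality, $g-\operatorname{tr}M$ is bounded by the second term of the claim. So the claim holds whenever $z+s\mathsf m\in\mathbb D$. This is the case at $z=E+i\eta/\theta$, and wherever $|g-b-i\pi|\le1$. Continuity in $z$ finishes the proof. ∎

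In one step of the descent we pass to $H'=H+\sqrt sA^\circ$, with $\eta/2\le s\le3\eta/4$, and to $\eta'=\theta\eta$. Primes denote the objects of $(H',E,\eta')$. Put
$$W=w'^{1/2}w^{-1/2},\qquad F=W^*W=\frac{2\theta}\pi\int_{\eta'}^\infty\operatorname{Im}\tilde G(E+iy)\,\frac{dy}{\sqrt{y^2-\eta'^2}} . \tag{5.3}$$
The part $y>h^{-C}$ is negligible, and the remaining measure has mass $\prec1$. Lemma 5.1 gives $\|W\|\prec1$. With $\theta=1$ it gives $R_\eta:=|H'-E-i\eta|^{-1}\prec R$.

Let $Q$ be the orthogonal projection, in the Hilbert–Schmidt space, onto the complement of $w'$. For the same $\sigma$,
$$\tilde A'=\theta^{-1/2}Q(W\tilde AW^*),\qquad K'=\theta^{-1}(Q\otimes Q)\big[(W\otimes W)K(W\otimes W)^*\big]. \tag{5.4}$$

**Lemma 5.3.** *Let $\varsigma\le\min(\theta,\varsigma')$. Suppose that for $z=E+iy$, $\eta'\le y\le\eta$, one has $\operatorname{Im}\operatorname{tr}G\asymp1$, $\|Z\|_2\prec\theta\sqrt n$ and $\|WZW^*\|\prec\varsigma'$. Then the new triple satisfies (R1) with $\varsigma'$.*

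*Proof.* We have $R'\lesssim R_\eta+\Delta$ with $\Delta=\int_{\eta'}^\eta\operatorname{Im}G(E+iy)\,dy/y$. Hence $\operatorname{Tr}w'\prec n'$. From $\Delta\lesssim\theta^{-1}\eta R_\eta^2$ we get $\|\tilde\Delta\|\prec\theta^{-1}$ and $\operatorname{Tr}\tilde\Delta\prec\theta^{-1}n$. By (4.5),
$$\tilde\Phi(\tilde\Delta)=O_\prec(w)+\int_{\eta'}^\eta\operatorname{Im}Z\,\frac{dy}y .$$
Since $F\prec\theta(1+\tilde\Delta)$, it follows that $\theta^{-1}W\tilde\Phi(F)W^*\prec w'+\varsigma'$ and $\theta^{-1}\operatorname{Tr}F\tilde\Phi(F)\prec n'$. The projection $Q$ adds only a term $\prec\theta^{-1}\upsilon^2w'^2$. ∎

In this situation $Q$ has completely bounded norm $\prec1$, so $Q\otimes Q$ has norm $\prec1$ on $S^p$ for $p\ge2$. For a fresh copy of $A$, the two centrings differ by a scalar $\prec\upsilon\eta^{1/2}$. Moreover (5.4) shows that, in operator norm,
$$K'(\tilde G')-cw'=WZW^*+O_\prec(\theta^{-C}\|K\|) \tag{5.5}$$
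for $z\in\mathbb D'$, where $\tilde G'$ is $G$ with the new weight. This remains true if $G$ contains further noise of strength at most $\eta'$, or if $\sigma^2$ is changed by $O_\prec(\|K\|)$.

To control $Z$ we separate the parts of low and high degree in the noise. For an integer $m$ put
$$f_{\rm hi}=\prod_{i=0}^{m-1}(1-2^{i/2}\mathsf P)f,\qquad f-f_{\rm hi}=\sum_{i=1}^mc_i\mathsf P^if,\qquad\sum_ic_i=1. \tag{5.6}$$
Here $\mathsf P$ may act on all of the noise or on an independent part of it. For a linear map $\mathcal M$ on matrices, let $[\mathcal M]^2$ be the larger of the norms of $\sum\mathcal M(e_{ij})^*\mathcal M(e_{ij})$ and $\sum\mathcal M(e_{ij})\mathcal M(e_{ij})^*$, where $e_{ij}$ are matrix units. Thus $[K]^2=\|\operatorname{Tr}_1K^2\|$, and the map $Y\mapsto Z^*YZ$ has $[\,\cdot\,]=\|Z\|\|Z\|_2$.

**Lemma 5.4.** *Let $\|K\|\prec h^{\gamma'}$, let $p$ be even, and let $\mathcal M$ have norm at most $1/h$ on $S^2$. For $m$ large in terms of $p$, $\gamma'$ and $d$, and $z\in\mathbb D'$,*
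$$\|\mathcal M(\tilde G_{\rm hi})\|_p\prec\theta^{-Cm}\big(h+N^{1/p}n^{-1/2}[\mathcal M]\big).$$

*Proof.* Since $\nabla\mathsf P=2^{-1/2}\mathsf P\nabla$, we can apply (P1) $m$ times. This bounds $f_{\rm hi}$ by the $m$-th derivative of $f$ in independent Gaussian directions. By Lemma 5.1 it suffices to estimate $\mathcal M(Y)$ for
$$Y=Y_0\tilde A^{(1)}Y_1\cdots\tilde A^{(m)}Y_m,$$
with fixed contractions $Y_i$ and independent copies $\tilde A^{(i)}$.

Now $\|\mathcal M(Y)\|_p^p$ is a linear functional, of norm at most $h^{-C_p}$, of $Y^{\otimes p/2}\otimes(\Theta Y\Theta^{-1})^{\otimes p/2}$. The expectation of this tensor is a product of contractions and of $m$ factors $\mathbb E\tilde A^{\otimes p}$. By Wick's formula,
$$\|\mathbb E\tilde A^{\otimes p}-\mathbb E(\sigma\tilde\Xi)^{\otimes p}\|\prec h^{\gamma'}.$$
Form the alternating sum of $\mathbb E\|\mathcal M(Y)\|_p^p$ over all ways of replacing some of the $\tilde A^{(i)}$ by independent copies of $\sigma\tilde\Xi$. It is $\prec h^{m\gamma'-C_p}\le h^p$.

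Every term except the original one contains a factor $\tilde\Xi$. Conditionally on the other factors, $Y$ is then Gaussian with covariance operator $\prec1/n$. So (P2) bounds the term by $N(n^{-1/2}[\mathcal M])^p$. This bounds one moment, and (P3) gives the rest. ∎

The first step upgrades the Hilbert–Schmidt bound on $Z$ from Proposition 4.3 to an operator bound.

**Proposition 5.5.** *Start from the triple of Proposition 4.3, with $\eta/2\le s\le3\eta/4$. There are a ratio $\theta=\theta_0$ and $\gamma_1>0$ such that the new triple satisfies (R1) with $\varsigma'=h^{\gamma_1}$, and $\|K'\|+\|K'\|_2/n'\prec h^{\gamma_1}$. Moreover, after adding further noise of strength at most $\eta'$,*
$$|\operatorname{tr}G(z)-b-i\pi|+\|K'(\tilde G'(z))-cw'\|\prec h^{\gamma_1}\qquad(|z-E|\le\eta/2,\ \operatorname{Im}z\ge\theta^2\eta).$$

*Proof.* Choose $p$ with $N^{1/p}\le h^{-\gamma/10}$, then $m$, and then $\theta$ with $\theta^{-Cm}\le h^{-\gamma/10}$. Put $\vartheta=\theta^{1/10}$. Lemmas 5.1 and 5.2 give the bound on $\operatorname{tr}G$, as well as $\|Z\|_2\prec\theta^{-C}h^\gamma\sqrt n$. By Lemma 5.3, (5.4) and (5.5), it remains to show that $\|WZ(z)W^*\|\prec\vartheta$ for $|z-E|\le\eta$. By Proposition 4.3(1) the centring of the noise can be ignored.

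Apply (5.6) to $\tilde G(z)-\tilde G(z+i\vartheta\eta)$. The terms with $\mathsf P^i$ have norm $\prec\vartheta$, by Proposition 4.3(4) with $k=2$. Lemma 5.4 and (5.1) control the remainder. Hence
$$\|Z(z)-Z(z+i\vartheta\eta)\|\prec\vartheta .$$

Now split off from the noise in $H'$ an independent part $\omega_2$ of strength $\vartheta^6\eta$. Let $Z_1$ be $Z(z+i\vartheta\eta)$ computed without $\omega_2$ and without the further noise. By the resolvent identity the two differ by $\prec\vartheta^{-2}\vartheta^3$. Also $\|Z_1\|\prec\vartheta^{-1}$ and $\|Z_1\|_2\prec\theta^{-C}h^\gamma\sqrt n$.

In (5.3) the range $y\ge\eta$ contributes $\prec\theta$ to $F$. To the rest apply (5.6), with respect to $\omega_2$ alone. The terms with $\mathsf P^i$ are $\prec\theta\vartheta^{-6}$, by Proposition 4.3(4) with $k=1$. Lemma 5.4 applies to the remainder with $\mathcal M(Y)=Z_1^*YZ_1$. Therefore
$$\|WZ_1\|^2=\|Z_1^*FZ_1\|\prec\theta\vartheta^{-8}=\vartheta^2. \qquad ∎$$

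We now fix the parameters of all later steps. Put $\tau=h^{\gamma_1/10}$, choose an even $p\ge10$ with $N^{1/p}\le\tau^{-1/10}$, and set
$$\varsigma=\tau^{1/p},\qquad e=n^{-1/p}\varsigma^{1/2}+n^{-1/3},\qquad\kappa=n\tau^4+\theta^{-C_1}\tau,$$
with a large absolute constant $C_1$. Given $a>0$ we work with $n\ge h^{-a}$. The exponent of $\theta$ is small in terms of $a$, $p$ and $\gamma_1$.

**Definition 5.6.** A triple is *regular* if it satisfies (R1) and

**(R2)** $\quad\|K\|_p\prec\tau$ and $\|K\|_2\prec\kappa$;

**(R3)** $\quad\operatorname{tr}(H-z)^{-1}-b-i\pi\prec e$ and $\|Z(z)\|_p\prec\varsigma$, for $z\in\mathbb D$ and $0\le s\le\eta$.

The triple produced by Proposition 5.5 is regular.

**Proposition 5.7.** *If $(H,E,\eta)$ is regular and $n\ge h^{-a}$, then $(H+\sqrt{\eta/2}\,A^\circ,E,\theta\eta)$ is regular with probability $1-O(h^\infty)$. The constants $b,c$ are unchanged, and $\sigma^2$ changes by $O_\prec(\tau)$.*

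*Proof.* We first record that
$$n^{2/p-1}\|\operatorname{Tr}_1K^2\|_{p/2}\prec\theta^{-C}\tau^2(n^{-1/2}+\tau^{1/2}). \tag{5.7}$$
For $n\le\tau^{-3}$ this follows from the last identity in (5.1), and for larger $n$ from the preceding bound.

*Conditions (R3) and (R1).* Let $\eta/2\le s\le\eta$ and $z\in\mathbb D'$. Lemma 5.2 gives $\operatorname{tr}G-b-i\pi\prec e$. From now on put $\mathsf m=c+\sigma^2(b+i\pi)$. By (4.5),
$$\|\tilde\Phi(\tilde G)-\mathsf mw\|_p\prec\|Z\|_p+1 .$$

The operator $\mathsf P^i$ averages over a part of the noise of strength $s_i=(1-2^{-i})s$. Apply (5.2) to this part. Its main term is the weighted resolvent with noise of strength $2^{-i}s$, at the point $z+s_i\mathsf m\in\mathbb D$. There (R3) applies. On the error term the map $K$ gains $\tau^{2/p}$, by (5.1). With (5.6), Lemma 5.4 and (5.7) we obtain for the $L^q$ norm $z_q$ of $\|Z\|_p$
$$z_q\prec\varsigma+\theta^{-C}\tau^{2/p}(z_q+1)+\theta^{-Cm}N^{1/p}\tau .$$
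Thus $\|Z\|_p\prec\varsigma$. By (R1), $\|Z\|_1\prec\theta^{-C}n$, so $\|Z\|_2\prec\theta^{-C}(\varsigma n)^{1/2}$. Lemma 5.3 and (5.5) now give (R1) and (R3) for the new triple.

The same bounds make the error in (5.2) small, in operator norm and in $n^{-1/2}\|\cdot\|_2$. Here and below, small means smaller than a sufficiently high power of $\theta$.

*Quantum ergodicity at the new scale.* Let $s=\eta/2$, $u=\tilde M(E)^*w\tilde M(E)$ and $\mathcal N=\{Y:\operatorname{Tr}Yu=0\}$. We claim that
$$\mathbb E\operatorname{Tr}(FYFY^*)\prec\theta^2\|Y\|_2^2\qquad(Y\in\mathcal N). \tag{5.8}$$
Let $\|Y\|_2=1$. By (5.3) we must show that $\mathbb E\operatorname{Tr}(\tilde G_1Y\tilde G_2Y^*)\prec1$, where $G_j=G(z_j)$, $z_j=E\pm iy_j$ and $\eta'\le y_1\le y_2$. In the lower half plane we use $\mathsf m_j=\bar{\mathsf m}$. If $y_1\ge\eta$, Lemma 5.1 suffices.

Otherwise integrate by parts as in (5.2). By (4.5), up to a small error the expectation equals
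$$\operatorname{Tr}(\tilde M_1Y\,\mathbb E\tilde G_2\,Y^*)+\frac{\sigma^2}{2n}\,\mathbb E\big[\operatorname{Tr}(Y\tilde G_2w\tilde G_1)\operatorname{Tr}(\tilde M_1w\tilde G_2Y^*)\big].$$
We have $\|\tilde M_1\|,\|\mathbb E\tilde G_2\|\prec1$, which bounds the first term. The last trace has mean $\prec\sqrt n$ and, by (P1), fluctuations $\prec\theta^{-C}\upsilon\sqrt n$. It thus remains to show that $\mathbb E\operatorname{Tr}(Y\tilde G_2w\tilde G_1)\prec\sqrt n$.

We have $\tilde G_2w\tilde G_1=\eta(\tilde G_1-\tilde G_2)/(z_1-z_2)$. For $y_2\le2\eta$, (5.2) and Cauchy's estimate show that its mean is
$$\Big(1+s\frac{\mathsf m_1-\mathsf m_2}{z_1-z_2}\Big)\tilde M_2w\tilde M_1,$$
up to an error that is small in $n^{-1/2}\|\cdot\|_2$. If $z_1$ and $z_2$ lie in the same half plane, the prefactor is one. Otherwise it is $O(\eta/y_2)$, while $\|\tilde M_2w\tilde M_1-u\|_2\prec\sqrt n\,y_2/\eta$ and $\operatorname{Tr}Yu=0$. For $y_2>2\eta$, insert $\tilde G(E+i\eta)$ into the difference $\tilde G_1-\tilde G_2$, and use the previous case and Lemma 5.1. This proves (5.8).

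*The $p$-norm of $K$.* Let $\pi_0$ be the projection onto $\mathcal N$ along $w$. Since $u$ and $w$ are comparable up to $h^{-o(1)}$, it has norm $\prec1$ on $S^2$ and completely bounded norm $\prec1$. As an operator on $S^2$,
$$K=\pi_0K+(1-\pi_0)K\pi_0^*+k\,n^{-1}|w\rangle\langle w|,\qquad k\prec\|K\| .$$
We replace $\sigma^2$ by $\sigma^2+k$. By (4.5) this removes the last term, up to an operator with $p$-norm $\prec\tau n^{2/p-1}$.

Let $K_1$ be $\pi_0K$ or $\pi_0K(1-\pi_0)^*$. By (5.4) it suffices to show that
$$\|K_1^*(F\otimes F)K_1\|_{p/2}\prec\theta^2\tau^2 .$$
For the expectation of this operator, that is (5.8). By (P1) its fluctuation is bounded through terms $K_1^*(Y_1\tilde AY_2\otimes Y_3)K_1$ and their mirror images, with an independent $\tilde A$ and $\|Y_j\|\prec\theta^{-C}$.

By (P2) and Hölder's inequality, such a term has norm $\prec\theta^{-C}\tau\|(\tilde\Phi\otimes\mathrm{id})(\mathsf B)\|_{p/2}^{1/2}$, where $\mathsf B=(Y\otimes1)K_1K_1^*(Y^*\otimes1)$ and $\|Y\|\le1$. Split $\tilde\Phi$ into $K$ and its Gaussian part. By (5.1), $\|(K\otimes\mathrm{id})(\mathsf B)\|_{p/2}\prec\tau^{2+4/p}$.

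The Gaussian part is at most $Cn^{-1}w\otimes\operatorname{Tr}_1K_1K_1^*$, up to a centring term of norm $\prec\tau^2/n^2$. Here we use that $\Xi$ is a sum of two matrices with the law of the unitary ensemble. The operator $K_1$ differs from $K$ or from $0$ by an operator of rank one and norm $\prec\tau$, so (5.7) applies. The fluctuation is therefore $\tau^2$ times a small number. Hence $\|K'\|_p\prec\tau$.

*The $2$-norm of $K$.* Keep the new $\sigma$, and apply $\pi_0$ to both tensor factors of $K$. The result $K_2\in\mathcal N\otimes\mathcal N$ has $\|K_2\|\prec\tau$ and $\|K_2\|_2\prec\kappa$. It gives the same $K'$, since $Q(WwW^*)=0$. Hence
$$\|K'\|_2^2\le\theta^{-2}\operatorname{Tr}\big[K_2(F\otimes F)K_2(F\otimes F)\big].$$
By (P1) this trace has fluctuations $\prec\theta^{-C}\upsilon\kappa^2$. If the two tensor factors carried independent copies of $F$, (5.8) would bound its mean by $\theta^4\kappa^2$.

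Interpolate between independent and equal copies of the noise. The derivative is an average of terms
$$\operatorname{Tr}\big[K_2\,\mathsf Y_1(\mathbb E\tilde A\otimes\tilde A)\mathsf Y_2\,K_2\,\mathsf Y_3\big],\qquad\|\mathsf Y_j\|\prec\theta^{-C}.$$
Terms in which the two factors $\tilde A$ are separated by $K_2$ take this form after applying $Y\mapsto\Theta Y^*\Theta^{-1}$ in the second tensor factor. By (4.5), $\mathbb E\tilde A\otimes\tilde A$ is a bounded operator of rank one plus an operator of norm $\prec\upsilon^2$. Each term is thus $\prec\theta^{-C}(\tau^2+\upsilon^2\kappa^2)$. Altogether
$$\|K'\|_2\prec\theta\kappa+\theta^{-C}\tau,$$
with an absolute constant $C$. For $C_1\ge C$ this is the required bound. ∎

## 6. Random matrix statistics

For $\beta=4$ the eigenvalues come in Kramers pairs, and we count each pair once. Put $\varrho_1=\varrho$ and $\varrho_4=\varrho/2$.

**Theorem 6.1 (Random matrix statistics).** *Let $M$ be a closed connected manifold of dimension $d\ge2$ and negative curvature, and let $(\mathcal E,\nabla,\Theta)$ satisfy (I). Let $E_k$ be the eigenvalues of the Hamiltonian (2.1), with $0<\mu\le\mu_0(d)$. Let $E$ be independent of $\xi$, with a fixed probability density on $[-1,1]$. Then, as $h\to0$, the point process formed by the numbers*
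$$x_k=\frac{\pi\varrho_\beta}h\Big(E_k-\frac12-hE\Big)$$
*converges in law, for the vague topology, to $\mathrm{Sine}_\beta$.*

*Proof.* By approximation in $L^1$ we may assume that $E$ has a density $g\in C_c^\infty(-1,1)$. Take $s_*=2\eta_0/3$ in (2.2), and fix $V$ as in section 5. By (S4) it suffices to treat the matrix $H_*=H+\sqrt{s_*}A$ on $\mathcal H$.

*Following a window.* Fix a small $a>0$. Put $\eta_1=\theta_0\eta_0$ and $\eta_{j+1}=\theta\eta_j$ for $j\ge1$. Let $j_*$ be the last index with $\eta_{j_*}\varrho\ge h^{-a}$; it is bounded in $h$. Put $s_j=\eta_j/2$ for $1\le j\le j_*$, and choose $s_0$ so that $\sum s_j=s_*$. With independent copies $A_j$, and starting from $H_0=H$ and $\mathsf E_0\in[-1,1]$, define
$$H_{j+1}=H_j+\sqrt{s_j}A_j,\qquad\mathsf E_{j+1}=\mathsf E_j+\sqrt{s_j}\langle A_j\rangle .$$
The bracket is that of $(H_j,\mathsf E_j,\eta_j)$. Then $H_{j_*+1}$ has the law of $H_*$. By Propositions 5.5 and 5.7 the triples with $j\ge1$ are regular with probability $1-O(h^\infty)$.

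The energy derivative of $\langle A\rangle$ is $\operatorname{Tr}(A^\circ\partial_ER^2)/\operatorname{Tr}R^2\prec\upsilon\eta^{-1/2}$, and successive brackets differ by $\prec\upsilon\eta^{1/2}$. So the map $\mathsf E_0\mapsto\mathsf E_{j_*+1}$ and its derivative differ from those of the identity by $O_\prec(h^c)$, for some $c>0$. A change of variables gives, for any function $O$ of the spectrum with $\sup|O|\prec1$,
$$\mathbb E\int g(E)\,O(H_*-E)\,dE=\int g(\mathsf E_0)\,\mathbb E\,O\big(H_{j_*}+\sqrt{s_{j_*}}A_{j_*}^\circ-\mathsf E_{j_*}\big)\,d\mathsf E_0+o(1). \tag{6.1}$$
It also shows that events of probability $O(h^\infty)$ on the right remain so on the left.

Let $x_i$ be the unfolded eigenvalues of $H_*-E$, and put $S(\zeta)=\sum_i(x_i-\zeta)^{-1}$. This equals $\pi^{-1}\operatorname{tr}G$ at the corresponding point. Thus $\operatorname{Im}S(ih^{-a})=1+o(1)$ with probability $1-O(h^\infty)$, for every small $a$. By a diagonal argument there is $\mathsf L\to\infty$ with $\mathsf L=h^{-o(1)}$ such that
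$$\mathfrak q:=\operatorname{Im}S(i\mathsf L)=1+o(1)\quad\text{with probability }1-O(h^\infty). \tag{6.2}$$
We shall apply Proposition 2.1 to $\mathfrak s=S-\operatorname{Re}S(i\mathsf L)$.

*The observable.* For a function $f$ of the $x_i$ put
$$\mathcal I(\zeta,f)=\Big(S(\zeta)^2+\tfrac{2-\beta}\beta S'(\zeta)\Big)f-\frac2\beta\sum_i\frac{\partial_if}{x_i-\zeta}.$$
Let $\psi\in C_c^\infty(\frac12,2)$ equal one near $1$. Put $f_0=\psi(\mathfrak q)\prod_{j=2}^k\mathfrak s_j$ and $a_\pm=\frac12(1\mp i\mathfrak s_1/\mathfrak q)$, and define
$$O=\mathcal I(\zeta_1,f_0)-\mathcal I(i\mathsf L,a_+f_0)-\mathcal I(-i\mathsf L,a_-f_0).$$
The coefficients satisfy
$$a_++a_-=1,\qquad\sum_\pm a_\pm S(\pm i\mathsf L)=S(\zeta_1),\qquad S(\zeta_1)^2-\sum_\pm a_\pm S(\pm i\mathsf L)^2=\mathfrak s_1^2+\mathfrak q^2. \tag{6.3}$$

On the support of $\psi$ we have $\sum|x_i-i\mathsf L|^{-2}\le2/\mathsf L$. Hence $|O|\le\mathsf L^C\prec1$. Moreover, each derivative term with a pole at $\pm i\mathsf L$ is $O(\mathsf L^{-1}(1+\max|\mathfrak s_j|)^{k+1})$. On the event (6.2), therefore,
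$$O=\mathcal L+o(1)(1+\max_j|\mathfrak s_j|)^{k+1}.$$
So we must prove that $\mathbb EO\to0$.

Fix $a$ much smaller than $\gamma_1/p$. Since $g$ is smooth, we may first average $O$ smoothly over energy shifts of size $\eta_{j_*}$. By (6.1) it remains to treat this average for $H+\sqrt sA^\circ$, where $(H,E,\eta)$ is now a fixed regular triple, $s=\eta/2$ and $h^{-a}\le n\le h^{-2a}$.

*Comparison.* Interpolate along
$$H+\sqrt{ts}\,A^\circ+\sqrt{(1-t)s}\,\sigma\Xi^\circ-(1-t)sc,\qquad0\le t\le1 .$$
The observable is a smooth function of finitely many traces of resolvents and their contour integrals, at distance $\gtrsim\eta/n$ from the real axis. The proof of Lemma 5.1 gives $\|\tilde G\|+\|\tilde G-\tilde G_0\|_2\prec n^C$ there.

Gaussian integration by parts produces two kinds of terms in the $t$-derivative of $\mathbb EO$. If both derivatives fall on one trace, they combine with the drift into a factor $K(\tilde G)-cw$, of norm $\prec\varsigma+n^C\tau$. If they fall on different traces, the term is $\prec n^C\|K\|_2$. As $n^C(\varsigma+\kappa)$ is bounded by a positive power of $h$, we may pass to $t=0$. We may also replace $\Xi^\circ$ by $\Xi$, because the shift $\sqrt s\langle\Xi\rangle\prec\eta/n$ is absorbed by the energy average.

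*The Gaussian ensemble.* Unfold the spectrum of $H-sc+\sigma\sqrt s\,\Xi$ around $E$. The eigenvalues have density proportional to $\prod_{i<j}|x_i-x_j|^\beta e^{-\mathsf U}$, where
$$\mathsf U(x)=\frac{|x|^2}{2\mathsf v}-\log\int\exp\Big(\mathsf v^{-1}\sum_ix_i\langle\psi_i,\mathsf H\psi_i\rangle\Big)\,d\psi,\qquad\mathsf v\asymp n .$$
Here $\mathsf H$ is the unfolded $H-sc$, and $d\psi$ is the invariant measure on eigenbases. Write $\partial_i\mathsf U=(x_i-y_i)/\mathsf v$.

The logarithm above is convex and symmetric in $x$, so the $y_i$ are ordered in the same way as the $x_i$. Also $x_i-y_i$ is the conditional mean of a diagonal matrix element of the unfolded noise. From $\|\tilde\Xi\|\prec1$ and $R_\eta\prec R$ we obtain
$$y_i\prec n+|x_i|,\qquad\#\{i:|x_i|\le t\}\prec n+t. \tag{6.4}$$

Let $x_*$ be the energy from which $O$ is computed. It is averaged over $|x_*|\lesssim n$. Integration by parts in the eigenvalues gives
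$$\mathbb EO=-\frac2\beta\,\mathbb E\Big[f_0\sum_i\partial_i\mathsf U\;\mathsf f(x_i-x_*)\Big],\qquad\mathsf f(x)=\frac1{x-\zeta_1}-\sum_\pm\frac{a_\pm}{x\mp i\mathsf L}.$$
By (6.3), $\sum_i\mathsf f(x_i-x_*)=0$ and $|\mathsf f(x)|\le\mathsf L^C/(1+x^2)$. We may thus subtract from $\partial_i\mathsf U$ its value at the eigenvalue nearest to $x_*$.

By monotonicity and (6.4), the oscillation of $y_i$ over $|x_i-x_*|\le t$ is $\prec t$ on average over $x_*$. The number of these eigenvalues is $\prec\min(t^2,n+t)$ for $t\ge1$, where the first bound uses $\mathfrak q\le2$. Summing over dyadic $t\le h^{-C}$, the averaged expectation is
$$\prec\sum_t\frac tn\cdot\frac{\min(t^2,n+t)}{t^2}\prec n^{-1/2}.$$
Hence $\mathbb EO\to0$, locally uniformly in the $\zeta_j$. Proposition 2.1 completes the proof. ∎

## 7. Discussion

Theorem 6.1 holds for every small $\mu$, and so also for some $\mu=\mu(h)\to0$. The potential then tends to zero in $C^\infty$. In two dimensions a potential can be traded for a conformal factor, which leads to a statement about individual Laplacians.

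**Corollary 7.1.** *On a closed surface of negative Euler characteristic, there is a residual set of smooth negatively curved metrics with the following property. Along a sequence $N_j\to\infty$, the distribution of the normalised spacings among the first $N_j$ Laplace eigenvalues converges to the spacing distribution of the GOE.*

*Proof.* Fix a negatively curved metric $g$ and an integer $k$. Let $E$ be uniform on $[-1,1]$, and put $e^{2u}=1+2hE-2\epsilon_h\xi$. For small $\mu$, with probability tending to one this defines a metric $e^{2u}g$, and it converges to $g$ in $C^k$. The operator $-\frac{h^2}2\Delta_{e^{2u}g}-\frac12$ is unitarily equivalent to
$$e^{-u}(\hat H-\tfrac12-hE)e^{-u}.$$
By the min-max principle, the factors $e^{-u}$ multiply each eigenvalue by $1+o(1)$. So the unfolded spectrum of $e^{2u}g$ near $h^{-2}$ converges to $\mathrm{Sine}_1$. The theorem with $h/\sqrt t$ in place of $h$ gives the same near $th^{-2}$, for every $t\in(0,1]$.

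The process $\mathrm{Sine}_1$ is ergodic, since its cluster functions decay [Me]. Hence, outside a set of $t$ of small expected measure, a window of many mean spacings at $th^{-2}$ has nearly the correct number of levels and nearly the GOE spacing distribution. By Weyl's law these windows account for almost all levels below $h^{-2}$.

Thus for each $j$ the set of metrics whose first $N$ spacings are within distance less than $1/j$ of the GOE law, in a metric for weak convergence and for some $N>j$, is dense. It is also open. Intersecting over $j$ gives the claim. ∎

Some condition on the spin is needed. Without spin-orbit coupling, a particle with spin $\frac12$ has $\Theta^2=-1$ and a chaotic translational motion. Its levels are nevertheless those of the spinless particle, so by Theorem 6.1 they follow the GOE rather than the GSE. As for quantum ergodicity in [BG], the translational motion alone does not decide the outcome. Condition (I) entered our proof at a single point, where it identified the kernel of $\mathbf X$ in Proposition 4.2.

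The theorem has three limitations. The potential depends on $\hbar$, the energy is averaged over a window of width $\hbar$, and time reversal symmetry is assumed. For a single metric we obtain convergence only along a subsequence. Whether the subsequence can be removed for almost every smooth metric remains open here.
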